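\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\rr{\mathbb R}
\def\cB{\mathcal B}\def\cM{\mathcal M}\def\cH{\mathcal H}\def\cU{\mathcal U}
\def\cN{\mathcal N}\def\cE{\mathcal E}\def\cP{\mathcal P}\def\cF{\mathcal F}
\def\ch{\mathfrak h}
\def\rg{\mathbf g}\def\rh{\mathbf h}\def\rw{\mathbf w}
\def\ii{\mathrm i}\def\e{\mathrm e}\def\one{\mathbf 1}
\def\coinf{C_{\rm c}^\infty}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\WF}{WF}

\begin{document}
\pagestyle{plain}
\title{Invariant Hadamard states and wedge reflections on spacetimes with stationary bifurcate Killing horizons}
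\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a free Klein-Gordon field on a spacetime of dimension at least $3$ with a stationary bifurcate Killing horizon has a Hadamard state invariant under the Killing flow. This happens if and only if the surface gravity is constant, the two wedges are exchanged by a conformal reflection preserving the Klein-Gordon operator, and the stationary part of this operator is subcritical.

Under these three conditions we construct the Hartle-Hawking-Israel state and prove that it is pure, invariant and Hadamard. No mass gap, no compactness of the bifurcation surface and no condition at infinity is needed. For the converse we recover the reflection from the state by solving an inverse problem. For a minimally coupled field of constant mass the reflection is an isometry.
\end{abstract}
\maketitle

\section{Introduction}

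This paper is about the Killing invariant Hadamard states of a free scalar field on a spacetime with a bifurcate Killing horizon. The basic example is the state on the Kruskal spacetime proposed by Hartle and Hawking \cite{HH} and by Israel \cite{I}, the HHI state. Kay \cite{K1} constructed it on the union of the two exterior wedges, as a {\em double KMS state}.

Kay and Wald \cite{KW}, see also \cite{K2}, proved that invariant Hadamard states are unique on a subalgebra associated with the horizon, and thermal at the Hawking temperature on a part of this subalgebra. They also obtained non-existence theorems for the Kerr and Schwarzschild-de Sitter spacetimes.

Existence on the whole spacetime was proved by Sanders \cite{S1} for static horizons and a positive potential; another proof is in \cite{G1}. G\'erard \cite[Thm. 1.1]{G2} treated stationary horizons. His theorem assumes a compact connected bifurcation surface, a potential $m\geq m_0^2>0$, a Killing field that is uniformly time-like near infinity, bounds on the lapse and shift, and a complete Cauchy surface.

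All these existence theorems assume a {\em wedge reflection}, that is, an isometry exchanging the two wedges. Such a reflection exists near the bifurcation surface of an analytic spacetime \cite{KW}, but for a smooth metric the two wedges can be modified independently. Kay and Lupo \cite{KL} conjectured that no invariant Hadamard state exists on the Kruskal spacetime with a reflecting wall in one wedge only, and proved an analogue for the massless field in two-dimensional Minkowski space.

We give necessary and sufficient conditions for the existence of an invariant Hadamard state when the horizon is stationary. The wedge reflection turns out to be necessary, up to a conformal factor. The other hypotheses of \cite{G2} can be replaced by two weaker conditions, which are also necessary.

\subsection{Results}
\subsubsection{Bifurcate Killing horizons}\label{setting}
Throughout the paper $(M,\rg)$ is a connected globally hyperbolic spacetime of dimension $d\geq2$ and signature $(-+\cdots+)$, and $V$ is a complete Killing field with flow $\Phi_t$. We assume that $\cB=\{V=0\}$ is a non-empty submanifold of codimension $2$, contained in a smooth space-like Cauchy surface $\Sigma$, and that $V$ is time-like on $\Sigma\setminus\cB$. The surface $\cB$ may be non-compact and disconnected. Its surface gravity $\kappa>0$ is locally constant.

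On $\Sigma$ we write $V=Nn+\rw$, with $n$ the future unit normal and $\rw$ tangent to $\Sigma$. The {\em wedges} $\cM^\pm$ are the domains of dependence of $\Sigma^\pm=\{\pm N>0\}$. The Klein-Gordon operator is
\[
P=-\Box_\rg+m,\qquad m\in C^\infty(M;\rr),\quad Vm=0,
\]
with no sign condition on $m$. Its stationary part is the quadratic form
\[
Q[a]=\int_{\Sigma^+}\big(|da|_\rh^2-N^{-2}|\rw a|^2+m|a|^2\big)N\,d\sigma,\qquad a\in\coinf(\Sigma^+),
\]
where $\rh$ and $d\sigma$ are the metric and the density induced on $\Sigma$.

\begin{definition}\label{defR}
A {\em conformal wedge reflection} is a smooth involution $R$ of an open neighborhood of $\cM^+\cup\cB\cup\cM^-$ which fixes $\cB$ pointwise, exchanges $\cM^+$ and $\cM^-$, and satisfies on $\cM^+\cup\cM^-$
\[
R^*V=V,\qquad R^*\rg=\Omega^2\rg,\qquad P\circ\Omega^{\frac{d-2}2}R^*=\Omega^{\frac{d+2}2}R^*\circ P,
\]
where $\Omega>0$ and $\Omega-1$ vanishes to infinite order at $\cB$. It is a {\em wedge reflection} if $\Omega=1$.
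\end{definition}
For $\Omega=1$ this is \cite[Def. 2.6]{S1} together with the condition $m\circ R=m$.

\subsubsection{Main results}
Consider the following conditions:
\begin{itemize}
\item[(C1)] $\kappa$ takes the same value on all components of $\cB$;
\item[(C2)] there exists a conformal wedge reflection;
\item[(C3)] $Q$ is {\em subcritical}: for each compact set $D\subset\Sigma$ there is $C_D>0$ with
\[
\int_{D}|a|^2N\,d\sigma\leq C_D\,Q[a],\qquad a\in\coinf(\Sigma^+).
\]
\end{itemize}

\begin{theorem}\label{thmA}
Assume {\rm (C1)--(C3)} and set $\beta=2\pi/\kappa$. Then $P$ has a quasi-free state $\omega_{\rm HHI}$ on $M$ with the following properties.
\begin{enumerate}
\item $\omega_{\rm HHI}$ is pure, Hadamard and invariant under $\Phi_t$.
\item On $\cM^+\cup\cM^-$ it equals the double $\beta$-KMS state $\omega_{\rm D}$.
\item It is the only quasi-free extension of $\omega_{\rm D}$ whose two-point function maps $\coinf(M)$ continuously into $C^\infty(M)$.
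\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmB}
Let $d\geq3$.
\begin{enumerate}
\item $P$ has a $\Phi_t$-invariant Hadamard state on $M$ if and only if {\rm (C1)--(C3)} hold. The conformal wedge reflection is then unique.
\item In this case the two-point functions of the invariant Hadamard states are exactly the sums $\Lambda_{\rm HHI}+\Lambda_0$, where $\Lambda_{\rm HHI}$ is that of $\omega_{\rm HHI}$ and $\Lambda_0$ is a smooth, real, symmetric kernel of positive type, annihilated by $P$ and by $V$ in each variable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\geq3$ and $m=\mu+\xi\,{\rm Scal}_\rg$, with real constants $(\mu,\xi)\neq(0,\frac{d-2}{4(d-1)})$. If $P$ has an invariant Hadamard state, then there is a wedge reflection. In particular $\cM^+$ and $\cM^-$ are isometric.
\end{corollary}

The proof of Thm. \ref{thmA} is in Sect. \ref{secHHI}. Thm. \ref{thmB} and Cor. \ref{cor} are proved in Sects. \ref{secUC}--\ref{secR}.

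\subsubsection{Some comments}
The name of (C3) comes from the theory of Schr\"odinger operators, see \cite{PT}. Under (C2) the set $\Sigma^+$ is connected, and the Poincar\'e inequality with weight $N$ gives (C3) as soon as $m\geq0$ and $m\not\equiv0$ on $\Sigma^+$. Therefore Thm. \ref{thmA} contains the existence theorems of \cite{S1,G2}. Compared with \cite{G2}, it removes hypotheses (H1ii), (H3) and (H4) there, apart from the constancy of $\kappa$, weakens (H2ii), and adds the invariance of the state on all of $M$.

For $m=0$, (C3) holds on the Kruskal spacetime. Indeed, if $r_0$ is the Schwarzschild radius, then $Nd\sigma$ is a multiple of $r^2dr\,d\theta$ and
\[
|a(r,\theta)|^2\leq r_0^{-1}\log\frac r{r-r_0}\int_{r_0}^\infty r'(r'-r_0)|\partial_ra(r',\theta)|^2dr' .
\]
So the massless HHI state is covered.

The conformal factor in (C2) cannot be dispensed with in general. An invariant conformal change of $(\rg,P)$ inside one wedge preserves the existence of invariant Hadamard states.

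Cor. \ref{cor} shows that existence is unstable. Multiply the Kruskal metric by $(1+\chi)^2$, where $\chi\geq0$ is smooth, invariant, non-zero, and supported on the orbits of a compact subset of $\Sigma^+$. The left wedge is still Ricci flat, while the right wedge has scalar curvature $-6(1+\chi)^{-3}\Box\chi\not\equiv0$. Hence for constant $m$ there is no invariant Hadamard state, however small $\chi$ is and however far it is from the horizon.

The states in Thm. \ref{thmB} are not assumed to be quasi-free or thermal. Statement (2) extends the uniqueness and thermality theorems of \cite{KW} to the two-point function on all of $M$, up to stationary solutions. We do not prove a converse for $d=2$. Nor do we treat time-like boundaries, so the conjecture of \cite{KL} is not covered.

\subsection{Main ideas of the proofs}
\subsubsection{Existence}
In \cite{S1,G1,G2} the state is obtained from the inverse of the Wick rotated operator, and the conditions at infinity in \cite{G2} serve to control this inverse. We do not use it. Each one-particle vector of $\omega_{\rm D}$ defines a solution of the Wick rotated equation, whose Dirichlet energy is half the squared norm of the vector. After this the analysis is local. Three ingredients are taken from \cite{G1,G2}: the smooth extension of the Wick rotated metric, the density of Cauchy data supported away from $\cB$, and the identification of two pseudodifferential operators by continuity of their symbols at $\cB$.

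\subsubsection{Thermality}
The two-point function of an invariant Hadamard state is universal on the horizon \cite{KW}. As a result, evolution by the imaginary time $\ii\beta/2$ acts there as a reflection, as in \cite{Se,KW}. We show that the fields on the horizon generate all fields in a wedge, apart from stationary ones. The use of unique continuation for such a purpose goes back to \cite{KW}. We combine the argument of Ionescu and Klainerman \cite{IK} and Lerner \cite{L} at $\cB$ with Tataru's theorem \cite{Ta} in the wedges. This gives the KMS property, (C1) and (C3).

\subsubsection{The inverse problem}
We obtain in this way a map $T$ from solutions in $\cM^+$ to solutions in $\cM^-$ which preserves the data on the horizon. It remains to show that $T$ comes from a map of points. We use the principle of the boundary control method \cite{BK}: unique continuation and duality localize the image of a point source. The closest results are those of S\'a Barreto \cite{SB} and Hora and S\'a Barreto \cite{HS} for asymptotically hyperbolic manifolds, and of Eskin \cite{E} for stationary metrics on bounded domains. They do not apply here, since our wedges are non-static and arbitrary at infinity and the data lie on a horizon. We give a direct proof in terms of the causal structure.

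\subsection{Notations}
Scalar products are antilinear in the first argument, and $\langle f,\phi\rangle=\int_Mf\phi\,d{\rm Vol}_\rg$. We write $p\ll q$ if $q\in I^+(p)$, and set
\[
I(p,q)=I^+(p)\cap I^-(q),\quad J(p,q)=J^+(p)\cap J^-(q),\quad J(A)=J^+(A)\cup J^-(A).
\]
We work with neutral fields. The charged field of \cite{G2} is a pair of neutral fields, and its HHI state is $\omega_{\rm HHI}\otimes\omega_{\rm HHI}$.

\section{Geometry of the horizon and of the wedges}\label{secgeo}
In this section we fix coordinates near $\cB$ and list the geometric facts needed later. See \cite{KW,S1} for background.

\subsection{The wedges}
The flow identifies $\rr\times\Sigma^\pm$ with $\cM^\pm$, and $V$ with $\partial_t$. The components of $\cM^+\cup\cM^-$ are globally hyperbolic, causally convex, and causally disjoint from each other and from $\cB$. In particular $I(p,q)\subset\cM^+$ if $p,q\in\overline{\cM^+}$. Since $\Sigma$ is connected, each component has a boundary point in $\cB$, so its Cauchy surfaces are not compact. The boundary of $\cM^\pm$ consists of $\cB$ and of null half-geodesics normal to $\cB$. These {\em generators} are orbits of $V$.

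Replacing $V$ by $-V$ exchanges the wedges. Results stated for $\cM^+$ will therefore also be used for $\cM^-$.

An open set is {\em good} if it is causally convex and relatively compact in a convex normal neighborhood. Every point has arbitrarily small good neighborhoods. Two points of a good set are causally, resp. chronologically, related iff the geodesic segment $[p,q]$ is causal, resp. time-like.

\subsection{Kruskal coordinates}\label{kruskal}
Near a point of $\cB$ choose future null normals $e_u,e_v$ to $\cB$ with $\rg(e_u,e_v)=-\frac12$ and $d\Phi_te_v=\e^{\kappa t}e_v$. We use $(u,v,\theta)\mapsto\exp_\theta(ue_u+ve_v)$ as coordinates on a small good set $O$. We fix a box $\cU=\{|u|,|v|<\epsilon_0\}\times\Gamma$ with closure in $O$, where $\Gamma\subset\cB$ is a coordinate ball. In these coordinates
\[
\Phi_t(u,v,\theta)=(\e^{-\kappa t}u,\e^{\kappa t}v,\theta),\qquad\cM^+=\{u<0<v\},\qquad\cM^-=\{v<0<u\}.
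\]
The hypersurfaces $\cH_A=\{u=0\}$ and $\cH_B=\{v=0\}$ are null. A {\em broken generator} is a curve $[p,\theta]\cup[\theta,q]\subset\cU$ with $\theta\in\Gamma$, $p=(u,0,\theta)$, $q=(0,v,\theta)$ and $u\leq0\leq v$.

By invariance, $\rg(\partial_u,\partial_v)$ and the metric induced on the sections $\{v={\rm const}\}$ are constant along the generators of $\cH_A$. So $\nabla u=-2\partial_v$ on $\cH_A$. This vector field is geodesic, hence $d\rg^{uu}=0$ on $\cH_A$, and
\begin{equation}\label{guu}
\rg^{uu}=O(u^2),\qquad\rg^{u\theta}=O(u),\qquad\rg^{uv}=-2+O(u).
\end{equation}
With $d\theta$ the Riemannian density of $\cB$, Green's formula reads
\begin{equation}\label{green}
\int_{u<0}(\phi PF-FP\phi)\,d{\rm Vol}_\rg=2\int_{\cH_A}\phi\,\partial_vF\,dv\,d\theta,\qquad F\in\coinf(\cU),\ \phi\in C^\infty(\cU).
\end{equation}
We set $\iota(u,v,\theta)=(-u,-v,\theta)$. This map does not depend on $e_u,e_v$, so it is defined near all of $\cB$. Each term in the Taylor series of $\rg$ at $\cB$ has as many factors $u,du$ as factors $v,dv$. Hence $\iota^*\rg-\rg$ vanishes to infinite order at $\cB$.

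The form $Q$ and the measure $Nd\sigma$ are intrinsic on the space of orbits in $\cM^+$. On any admissible $\Sigma$ the ratio $|u/v|$ is locally bounded above and below near $\cB$. It follows that (C3) does not depend on $\Sigma$.

\subsection{Conformal maps}\label{conf}
Let $d\geq3$ and $\Psi^*\rg'=\Omega^2\rg$. The transformation laws of the Christoffel symbols and of the Schouten tensor express the second derivatives of $\Psi$ and $\Omega$ in terms of $(\Psi,d\Psi,\Omega,d\Omega)$ and of the derivatives of the two metrics. Thus the value of this quadruple at one point determines $\Psi$ on a connected domain. Together with the Taylor series of the metrics, it also determines the Taylor series of $\Psi$ and $\Omega$. The point may be a point of $\cB$ up to which $\Psi$ is smooth.

A conformal wedge reflection has $dR=d\iota$ on $\cB$, because $dR$ is an isometric involution which commutes with $d\Phi_t$ and exchanges the wedges. So for $d\geq3$ it is unique on $\cM^+\cup\cB\cup\cM^-$.

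\section{Free Klein-Gordon fields}\label{secKG}
In this section we describe Hadamard states by their one-particle structures and prove two continuity properties.

\subsection{Classical solutions}
Let $G=G_{\rm ret}-G_{\rm adv}$ be the causal propagator and $\varrho\phi=(\phi,n\phi)|_\Sigma$. From \cite[Sect. 6.5]{DH} we use that $G:H^s_{\rm c}(M)\to H^{s+1}_{\rm loc}(M)$, and that $G$ is a Fourier integral operator with non-vanishing principal symbol. The latter implies:
\begin{itemize}
\item[(G)] if the principal symbol of a differential operator $A$ does not vanish at a null covector $(x,\xi)$, then the null geodesic defined by $(x,\xi)$ lies in the singular support of $GA\delta_x$. Moreover $\WF(G\delta_x)$ is the union of the null bicharacteristics passing over $x$.
\end{itemize}
On space-compact solutions in $\cM^+$, the conserved energy is the Hermitian form
\[
E(\phi,\phi)=\int_{\Sigma^+}|V\phi|^2N^{-1}d\sigma+Q[\phi|_{\Sigma^+}].
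\]
It satisfies
\begin{equation}\label{energy}
E(Gf,\phi)=\langle\bar f,V\phi\rangle,\qquad f\in\coinf(\cM^+).
\end{equation}

\subsection{Hadamard states}
The two-point function of a state, always assumed to be a distribution, can be written $\Lambda(\bar f,f')=(Kf|Kf')$. Here $K$ is a distribution with values in a Hilbert space $\ch$, with dense range, such that
\begin{equation}\label{ccr}
KP=0,\qquad2\Im(Kf|Kf')=-\langle f,Gf'\rangle\quad\hbox{for real }f,f'.
\end{equation}
Conversely each such {\em one-particle structure} defines a quasi-free state. This state is pure iff $K\coinf(M;\rr)$ is dense \cite[App. A]{KW}. If $\Lambda$ is invariant, there is a selfadjoint operator $L$ with $K(f\circ\Phi_{-t})=\e^{\ii tL}Kf$.

Let $\cN^+$ be the set of null covectors which are positive on future time-like vectors, and $\cN^-=-\cN^+$. The state is {\em Hadamard} iff $\WF(K)\subset\cN^+$, and two Hadamard two-point functions differ by a smooth kernel \cite{R,SVW}.

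\begin{lemma}\label{cont}
Let $K$ be Hadamard.
\begin{enumerate}
\item $K$ extends continuously to $H^{-1/2}_{\rm c}(M)$.
\item $Kf$ depends continuously on $\varrho Gf\in H^{1/2}_{\rm c}(\Sigma)\oplus H_{\rm c}^{-1/2}(\Sigma)$.
\item The data $\varrho Gf$ with $f\in\coinf(\cM^+\cup\cM^-)$ are dense in this space. So $\Lambda$ is determined by its restriction to $\cM^+\cup\cM^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a properly supported pseudodifferential operator $A$ of order $0$, smoothing near $\cN^-$, such that $f=Af+\overline{A\bar f}$ for all $f$. Then $KA$ is continuous on every $H^s_{\rm c}(M)$. By \eqref{ccr} we have $\|K\bar h\|^2\leq\|Kh\|^2+|\langle\bar h,Gh\rangle|$. Taking $h=A\bar f$ gives (1). For (2), write $Kf=K[P,\chi]Gf$, where $\chi$ goes from $0$ to $1$ between two Cauchy surfaces, and use the energy estimates. Finally (3) holds because $\coinf(\Sigma\setminus\cB)$ is dense in $H^{\pm1/2}_{\rm c}(\Sigma)$.
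\end{proof}

For $\psi\in\ch$ we define a real solution $\phi_\psi\in L^2_{\rm loc}(M)$ by
\[
\langle f,\phi_\psi\rangle=2\Im(\psi|Kf),\qquad f\hbox{ real}.
\]
Note that $\phi_{Kf}=Gf$ for real $f$.

\begin{lemma}\label{reg}
Let $K$ be Hadamard and invariant, and let $k\geq0$ be an integer. Equip $\Dom L^k$ with its graph norm.
\begin{enumerate}
\item The map $\Dom L^k\ni\psi\mapsto\phi_\psi|_{\Sigma^\pm}\in H^{k+1/2}_{\rm loc}(\Sigma^\pm)$ is continuous.
\item $Kf\in\Dom L^k$ depends continuously on $\varrho Gf\in H_{\rm c}^{k+1/2}\oplus H_{\rm c}^{k-1/2}$.
\end{enumerate}
In particular $\phi_\psi$ is smooth in $\cM^\pm$ if $\psi\in\bigcap_k\Dom L^k$.
\end{lemma}
\begin{proof}
We have $KV=-\ii LK$, so (2) follows from Lemma \ref{cont}. By duality the same lemma gives $\varrho V^j\phi_\psi\in H^{1/2}_{\rm loc}\oplus H^{-1/2}_{\rm loc}$ for $j\leq k$. Thus $\partial_t^j\phi_\psi|_{\Sigma^\pm}\in H_{\rm loc}^{k-j+1/2}$ for $j=k,k+1$. The part of $P$ without $t$-derivatives is elliptic on $\Sigma^\pm$, so the equation gives the same for all $j\leq k$, by downward induction.
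\end{proof}

\section{The HHI state}\label{secHHI}
In this section we assume (C1)--(C3) and prove Thm. \ref{thmA}.

\subsection{Reduction to an isometric reflection}
Let $\Omega_1=\Omega$ on $\cM^-$ and $\Omega_1=1$ elsewhere. This invariant function is smooth near $\cB$, hence on $M$. Replace $\rg$ by $\Omega_1^2\rg$ and $P$ by $\Omega_1^{-(d+2)/2}P\Omega_1^{(d-2)/2}$. States for the two operators correspond bijectively, and the properties in Thm. \ref{thmA} are preserved. We may therefore assume $\Omega=1$. By \cite[Prop. 2.7]{S1} the Cauchy surface can then be chosen with $R\Sigma=\Sigma$.

\subsection{The energy space}
Let $D\subset\Sigma$ be compact, and let $\chi_1^2+\chi_2^2=1$ with $\chi_i$ smooth, $\chi_1\in\coinf(\Sigma)$ and $\chi_1=1$ near $D$. The IMS localization formula and $Q[\chi_2a]\geq0$ give $Q[\chi_1a]\leq Q[a]+C\int_{\supp\chi_1}|a|^2Nd\sigma$. Since $\rw$ vanishes to second order at $\cB$, the tensor $\rh^{-1}-N^{-2}\rw\otimes\rw$ is positive definite up to $\cB$. So (C3) implies
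\begin{equation}\label{H1}
\int_D(|da|_\rh^2+|a|^2)N\,d\sigma\leq C'_D\,Q[a].
\end{equation}
Let $\cE$ be the completion for $E$ of the complex space-compact solutions in $\cM^+$. We write $\e^{\ii tL}$ for the unitary group $\phi\mapsto\phi\circ\Phi_{-t}$ on $\cE$, so that $L=\ii\partial_t$. By \eqref{H1} each element of $\cE$ defines a solution in $\cM^+$, and by \eqref{energy} it is determined by this solution. Complex conjugation is anti-unitary on $\cE$ and anticommutes with $L$.

For $f\in\coinf(\cM^+)$ define $e_f\in\cE$ by $E(e_f,\phi)=\langle\bar f,\phi\rangle$. Then $\e^{\ii tL}e_f=e_{f\circ\Phi_{-t}}$, so $e_f$ is a smooth vector for $L$. Identity \eqref{energy} says that $Gf=\ii Le_f$. Hence $L$ has dense range and $\Ker L=\{0\}$.

\subsection{The double $\beta$-KMS state}
Let $b(\lambda)=\big(\lambda/(1-\e^{-\beta\lambda})\big)^{1/2}$. Then
\begin{equation}\label{bose}
b(\lambda)^2-b(-\lambda)^2=\lambda,\qquad b(-\lambda)=\e^{-\beta\lambda/2}b(\lambda),\qquad\int_0^{\beta/2}\e^{-2s\lambda}b(\lambda)^2ds=\tfrac12.
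\end{equation}
We set $\ch=\cE$ and
\begin{equation}\label{double}
Kf=b(L)e_f,\qquad KR^*f=b(-L)e_f=\e^{-\beta L/2}Kf,\qquad f\in\coinf(\cM^+).
\end{equation}
For real $f,f'$ we get $2\ii\Im(Kf|Kf')=E(e_f,Le_{f'})=-\ii\langle f,Gf'\rangle$. For $R^*f,R^*f'$ the sign is opposite, as it should be since $R$ reverses time. The product $(Kf|KR^*f')$ is real because $b(\lambda)b(-\lambda)$ is even. So \eqref{ccr} holds on $\cM^+\cup\cM^-$. The associated quasi-free state is Kay's double $\beta$-KMS state $\omega_{\rm D}$ \cite{K1}; see \cite{S2} for KMS states on general stationary spacetimes.

\begin{lemma}\label{pure}
$K\coinf(\cM^+\cup\cM^-;\rr)$ is dense in $\cE$.
\end{lemma}
\begin{proof}
Its real orthogonal complement is invariant under $\e^{\ii tL}$, hence under $\chi(L)$ for real even $\chi\in\coinf(\rr)$. It suffices to consider a vector $\psi$ in this complement with bounded spectral support. The two solutions $b(\pm L)\psi$ are purely imaginary, that is, $b(\pm L)\psi=-b(\mp L)\bar\psi$. Hence $b(L)^2\psi=b(-L)^2\psi$, so $L\psi=0$ and $\psi=0$.
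\end{proof}

\subsection{The Wick rotation}
The substitution $\partial_t\to\ii\partial_s$ turns $P$ into the elliptic operator $P^{\rm e}=-\Delta_{\rg^{\rm e}}+m$ on $[0,\frac\beta2]\times\Sigma^+$, where
\[
\rg^{\rm e}=N^2ds^2+\rh_{jk}(dy^j-\ii\rw^jds)(dy^k-\ii\rw^kds).
\]
Let $(r,\theta)$ be Gaussian coordinates for $\cB$ in $\Sigma$. By \cite[Prop. 2.4]{G2}, whose proof is local on $\cB$, we have $R(r,\theta)=(-r,\theta)$ and
\[
\rh=dr^2+\mathbf k,\qquad N=r(\kappa+r^2N_1),\qquad\rw=r^3w_0\partial_r+r^2w_1\cdot\partial_\theta,
\]
where $\mathbf k,N_1,w_0,w_1$ and $m$ are smooth in $(r^2,\theta)$. Put $x_1+\ii x_2=r\e^{\ii\kappa s}$. The tensors $r\,dr$, $r^2ds$ and $dr^2+\kappa^2r^2ds^2$ are smooth in $(x_1,x_2)$. So, as in \cite[Prop. 2.5]{G2}, $\rg^{\rm e}$ extends smoothly to $r=0$, where it is Riemannian.

Since $\kappa\beta/2=\pi$, adding $\cB$ to $[0,\frac\beta2]\times\Sigma^+$ gives a manifold with boundary $M^{\rm e}$, equal to $\{x_2\geq0\}$ near $\cB$. We identify its boundary with $\Sigma$ by $(0,y)\mapsto y$ and $(\frac\beta2,y)\mapsto Ry$. The normal $n=N^{-1}(\partial_t-\rw)$ becomes
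\[
\nu=N^{-1}(\ii\partial_s-\rw),\qquad\hbox{equal to }N^{-1}(\ii\kappa x_1\partial_{x_2}-\rw)\hbox{ near }\cB.
\]
This complex vector field is smooth and transverse along all of $\Sigma$.

For $\psi\in\cE$ and $0<s<\beta/2$ we set $U_\psi(s,\cdot)=\big(\e^{-sL}b(L)\psi\big)|_{\Sigma^+}$. Then $P^{\rm e}U_\psi=0$ in the interior of $M^{\rm e}$.

\begin{lemma}\label{trace}
The map $\psi\mapsto U_\psi$ is continuous from $\cE$ to $H^1_{\rm loc}(M^{\rm e})$, boundary included. The map $\psi\mapsto(U_\psi,\nu U_\psi)|_\Sigma$ is continuous from $\cE$ to $H^{1/2}_{\rm loc}(\Sigma)\oplus H^{-1/2}_{\rm loc}(\Sigma)$.
\end{lemma}
\begin{proof}
By \eqref{H1} and the last identity in \eqref{bose},
\begin{align*}
&\int_0^{\beta/2}\!\!\int_{D\cap\Sigma^+}\big(N^{-2}|\partial_sU_\psi|^2+|d_yU_\psi|^2_\rh+|U_\psi|^2\big)N\,d\sigma\,ds\\
&\qquad\leq C\int_0^{\beta/2}\|\e^{-sL}b(L)\psi\|^2ds=\frac C2\|\psi\|^2.
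\end{align*}
The left side is equivalent to the squared $H^1$ norm on the corresponding compact part of $M^{\rm e}$. An $H^1$ solution of $P^{\rm e}U=0$ has a trace in $H^{1/2}_{\rm loc}$ and, by Green's formula, a conormal derivative in $H^{-1/2}_{\rm loc}$. Both depend continuously on $U$.
\end{proof}

Let $\phi^\psi$ be the solution on $M$ with $\varrho\phi^\psi=(U_\psi,\nu U_\psi)|_\Sigma$. Then
\begin{equation}\label{restr}
\phi^\psi=b(L)\psi\hbox{ in }\cM^+,\qquad\phi^\psi=R^*b(-L)\psi\hbox{ in }\cM^-.
\end{equation}
If $\psi$ has bounded spectral support, this follows by comparing Cauchy data. The general case follows by continuity, in the sense of distributions.

\begin{lemma}\label{had}
$\WF(\phi^\psi)\subset\cN^-$ for all $\psi\in\cE$.
\end{lemma}
\begin{proof}
By propagation of singularities we may work near a point of $\Sigma$. Near a non-characteristic hypersurface, a second order operator with two distinct normal roots is a product of first order factors, modulo tangentially smoothing operators; see \cite[Chap. IX]{Tay} and \cite[Chap. III]{Tr}. For $P$ and $P^{\rm e}$ this gives classical first order pseudodifferential operators $A,A^{\rm e}$ on $\Sigma$ with the following local properties.
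\begin{itemize}
\item If $P\phi$ is smooth, then $\WF(\phi)\subset\cN^-$ iff $n\phi-A\phi$ is smooth on $\Sigma$.
\item If $U\in H^1_{\rm loc}(M^{\rm e})$ and $P^{\rm e}U$ is smooth, then $\nu U-A^{\rm e}U$ is smooth on $\Sigma$.
\end{itemize}
In both cases there are parametrices with any prescribed compactly supported trace. So these properties characterize $A$ and $A^{\rm e}$ modulo smoothing operators, and we may compute them in any coordinates.

Over $\Sigma^+$ the coefficients do not depend on $t$. Hence $N^2P=(\partial_t+\ii B_-)(\partial_t+\ii B_+)$ modulo smoothing terms, where $B_\pm$ do not depend on $t$ and have principal symbols $\pm N|\eta|_\rh-\rw\cdot\eta\gtrless0$. Then $N^2P^{\rm e}=-(\partial_s+B_-)(\partial_s+B_+)$ modulo smoothing terms. Consequently $A$ and $A^{\rm e}$ are both equal to $N^{-1}(-\ii B_+-\rw)$ on $\Sigma^+$, modulo smoothing operators. On $\Sigma^-$ the same computation applies with $B_+$ and $B_-$ exchanged.

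Thus the homogeneous terms of the symbol of $A-A^{\rm e}$ vanish over $\Sigma\setminus\cB$. By continuity they vanish everywhere. Therefore $n\phi^\psi-A\phi^\psi$ is smooth on $\Sigma$.
\end{proof}

\subsection{Proof of Thm. \ref{thmA}}
For $f\in\coinf(M)$ define $Kf\in\cE$ by $(Kf|\psi)=\langle\bar f,\phi^\psi\rangle$. By \eqref{restr} this extends \eqref{double}. We have $KP=0$, and by Lemma \ref{trace} the vector $Kf$ is continuous in $\varrho Gf\in H^{1/2}_{\rm c}\oplus H^{-1/2}_{\rm c}$. The form $\langle f,Gf'\rangle$ is continuous in the same topology. By the density in Lemma \ref{cont} (3), \eqref{ccr} holds on $M$. So $K$ defines a quasi-free extension $\omega_{\rm HHI}$ of $\omega_{\rm D}$.

It is pure by Lemma \ref{pure}. Lemma \ref{had} and the uniform boundedness principle give $\WF(K)\subset\cN^+$, so it is Hadamard. Its translate by $\Phi_t$ is Hadamard and has the same restriction to the wedges. By Lemma \ref{cont} it is invariant.

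For (3), let $\Delta$ be the difference of the two-point functions of two such extensions. It is a symmetric bisolution. If $f$ is supported in the wedges, the smooth solution $\Delta f$ vanishes in the wedges. So its Cauchy data vanish, and $\Delta f=0$. By symmetry $\Delta f$ then vanishes in the wedges for every $f\in\coinf(M)$, and the same argument gives $\Delta=0$. \qed

\section{Unique continuation}\label{secUC}
From now on $d\geq3$. In this section we state the unique continuation results that we need. They concern only the classical equation, for any smooth invariant $m$. They rest on two known theorems.
\begin{itemize}
\item[(U1)] (H\"ormander \cite[Thm. 28.3.4]{H1}, see also \cite[Thm. 2.2]{LL}.) Let $\{\vartheta=0\}$ be a non-characteristic hypersurface through $z$. Assume that $(\vartheta\circ\gamma)''<0$ at $z$ for every null geodesic $\gamma$ tangent to it at $z$. Then a smooth solution near $z$ which vanishes in $\{\vartheta<0\}$ vanishes near $z$.
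\item[(U2)] (Tataru \cite{Ta}, see also \cite{H2,RZ}.) Let $z\in\cM^\pm$, so that $V$ is time-like at $z$. A smooth solution near $z$ which vanishes on one side of a time-like hypersurface through $z$ vanishes near $z$.
\end{itemize}
For a distribution $\phi$ on a wedge, $S(\phi)$ denotes the closure in $M$ of its support. The first lemma is a form of the time-like tube theorem, compare \cite{St}.

\begin{lemma}\label{tube}
Let $\phi$ be a distributional solution in $\cM^+$.
\begin{enumerate}
\item Let $O$ be good. Let $p_s,q_s$, $s\in[0,1]$, be continuous paths in $(O\cap\overline{\cM^+})\setminus S(\phi)$ with $p_s\ll q_s$ for $s>0$. If the segment $[p_0,q_0]$, which may be a point, misses $S(\phi)$, then $\phi=0$ in $I(p_1,q_1)$.
\item If $\phi$ vanishes on a non-empty invariant open subset of a component of $\cM^+$, then it vanishes on this component.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{horUC}
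Let $\phi$ be a distributional solution in a neighborhood in $M$ of a broken generator $\ell$, with $\supp\phi\subset\overline{\cM^+}$. Then $\phi=0$ near $\ell$.
\end{lemma}

Near the corner of $\ell$, Lemma \ref{horUC} is essentially due to \cite{IK,L}. Both lemmas are proved in Appendix \ref{app}.

\section{Invariant Hadamard states}\label{secinv}
In this section $(K,\ch,L)$ is the one-particle structure of an invariant Hadamard state. We show that it is thermal in each wedge, up to stationary terms, and deduce (C1) and (C3).

\subsection{The field on the horizon}
Fix a box $\cU$ as in Subsect. \ref{kruskal} and let $\beta=2\pi/\kappa$, with $\kappa$ the surface gravity on $\Gamma$. By Lemma \ref{cont} we can set, for $F\in\coinf(\cU)$,
\begin{gather*}
k_AF=K(\one_{u<0}PF),\qquad k_BF=K(\one_{v<0}PF),\\
k^+F=K(\one_{\cM^+}PF),\qquad k^-F=K(\one_{\cM^-}P(F\circ\iota)).
\end{gather*}
Below, $\chi\in\coinf(\rr)$ is a real cutoff equal to $1$ near $0$.

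The vector $k_AF$ depends only on $F|_{\cH_A}$. Indeed, if $F=0$ on $\cH_A$, then $P(\chi(u/\epsilon)F)$ is bounded by \eqref{guu}, so it tends to $0$ in $L^2$, while $\one_{u<0}(1-\chi(u/\epsilon))F$ is a test function. We extend $k_A$ to all $F\in\coinf(\rr_v\times\Gamma)$ by the rule $k_A(F(\e^{-\kappa t}v,\theta))=\e^{\ii tL}k_AF$.

The next formula is due to Kay and Wald \cite{KW}. We include a proof that applies in our setting.

\begin{lemma}\label{KWf}
Let $\hat F(\tau,\theta)=\int\e^{\ii\tau v}F(v,\theta)dv$. Then
\begin{equation}\label{KWe}
(k_AF|k_AF')=\frac1\pi\int_\Gamma\int_0^\infty\overline{\hat F}\,\hat F'\,\tau\,d\tau\,d\theta.
\end{equation}
The same holds for $k_B$, with $u$ in place of $v$.
\end{lemma}
\begin{proof}
In $\cU\cap\{u<0\}$ we have $G_{\rm ret}(\one_{u<0}PF)=F$. For real $F,F'$ it follows from \eqref{ccr} and \eqref{green} that
\[
\Im(k_AF|k_AF')=-\tfrac12\int_{u<0}(F'PF-FPF')\,d{\rm Vol}_\rg=\int F\partial_vF'\,dv\,d\theta.
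\]
The right side of \eqref{KWe} has the same imaginary part. So the difference $\Delta$ of the two sides, extended bilinearly from real functions, is symmetric.

Next we claim that $\|k_A(\e^{\ii\tau v}F)\|=O(\tau^{-\infty})$ as $\tau\to+\infty$, if $F$ is supported near a point of $\Gamma$. Near this point, solve the eikonal equation for a function $\hat v$ equal to $v$ on $\cH_A$. Then $d\hat v\in\cN^+$, and $\nabla\hat v$ is transverse to $\cH_A$. The transport equations give a symbol $a(x,\tau)$ equal to $F$ on $\cH_A$, with $P(\e^{\ii\tau\hat v}a)=O(\tau^{-\infty})$. For a small fixed $\epsilon$,
\[
k_A(\e^{\ii\tau v}F)=K\big(\one_{u<0}[P,\chi(u/\epsilon)]\e^{\ii\tau\hat v}a\big)+O(\tau^{-\infty}).
\]
The argument of $K$ is $\e^{\ii\tau\hat v}$ times a smooth, compactly supported symbol. So the claim follows from $\WF(K)\subset\cN^+$.

Now test $\Delta$ against fixed functions of $\theta$ and $\theta'$, to get a distribution in $(v,v')$. Localize it near $(0,0)$ and pair it with $\e^{\ii(\tau v+\tau'v')}$. By the claim and the Cauchy-Schwarz inequality, the result decays rapidly in all directions outside $\{\tau\geq0,\tau'\leq0\}$. By symmetry the same holds outside $\{\tau\leq0,\tau'\geq0\}$. So the distribution is smooth near $(0,0)$. But $\Delta(F,F')$ does not change when $F,F'$ are replaced by $F(\lambda v,\theta),F'(\lambda v,\theta)$. Letting $\lambda\to\infty$ gives $\Delta=0$.
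\end{proof}

By \eqref{KWe}, $\e^{\ii tL}$ acts by dilations on the closed spans of the ranges of $k_A$ and of $k_B$. On these spaces it therefore tends weakly to $0$ as $t\to\pm\infty$. In particular they are orthogonal to $\Ker L$.

\begin{lemma}\label{BW}
Let $F\in\coinf(\cU\setminus\cB)$. Then $k^+F$ is orthogonal to $\Ker L$, belongs to $\Dom\e^{-\beta L/2}$, and $\e^{-\beta L/2}k^+F=k^-F$.
\end{lemma}
\begin{proof}
Both $k^\pm F$ vanish if $\supp F$ misses $\partial\cM^+$. So we may assume that $F$ is supported in $\{v>0\}$ or in $\{u<0\}$.

In the first case $k^+F=k_AF$ and $k^-F=-k_A(F\circ\iota)$. Under \eqref{KWe}, the vector $\e^{\ii tL}k_AF$ corresponds to $\e^{\kappa t}\hat F(\e^{\kappa t}\tau,\theta)$. The function $\hat F$ is entire and rapidly decreasing in the closed upper half-plane. So this vector extends to a bounded continuous function on $0\leq\Im t\leq\pi/\kappa$, holomorphic inside. Its value at $t=\ii\pi/\kappa$ is $-\hat F(-\tau,\theta)$, which corresponds to $k^-F$.

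In the second case $k^+F=-k_BF$ and $k^-F=k_B(F\circ\iota)$. The argument is the same, with $\e^{-\kappa t}$ and the lower half-plane.
\end{proof}

The distribution $P(\one_{\cM^+}\phi_\psi)$ plays the role of the data of $\phi_\psi$ on the horizon. Its value on a real $F\in\coinf(\cU)$ is $2\Im(\psi|k^+F)$. The next lemma controls its part supported on $\cB$.

\begin{lemma}\label{corner}
Let $\psi\in\ch$, let $U\subset\cU$ be open, and assume $P(\one_{\cM^+}\phi_\psi)=0$ in $U\setminus\cB$.
\begin{enumerate}
\item $PV(\one_{\cM^+}\phi_\psi)=0$ in $U$.
\item If $\phi_\psi=0$ in $\cM^-$, then $P(\one_{\cM^+}\phi_\psi)=0$ in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F\in\coinf(U;\rr)$ and $F_\epsilon=\chi(u/\epsilon)\chi(v/\epsilon)F$. The value of $P(\one_{\cM^+}\phi_\psi)$ on $F$ is $\int_{\cM^+}\phi_\psi PF_\epsilon$ for all $\epsilon$. If $F=0$ on $\cB$, then $PF_\epsilon$ is bounded in $L^2$ and the measure of its support tends to $0$, so this value is $0$. Applied to $VF$, this proves (1).

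For (2) we may now take $F_\epsilon=\chi(u/\epsilon)\chi(v/\epsilon)F(0,0,\theta)$. Since $\one_{\cM^+}-\one_{\cM^-}=\one_{u<0}-\one_{v<0}$, the value is $2\Im(\psi|k_AF_\epsilon-k_BF_\epsilon)$. Both vectors are dilates of fixed ones, so they tend weakly to $0$.
\end{proof}

\subsection{Stationary terms}
\begin{proposition}\label{zero}
Let $\Pi$ be the orthogonal projection onto $\Ker L$. Then $(1-\Pi)K$ is an invariant Hadamard one-particle structure, and $\Lambda_0(\bar f,f')=(\Pi Kf|\Pi Kf')$ is a kernel as in Thm. \ref{thmB} {\rm (2)}.
\end{proposition}
\begin{proof}
Let $f$ be real and supported in a component $C$ of $\cM^+$, and let $\psi=\Pi Kf$. By the mean ergodic theorem $\phi_\psi$ is the limit of the time averages of $Gf$. So it is invariant and vanishes on all other components of $\cM^+\cup\cM^-$. Take a box around a point of $\cB\cap\partial C$. By Lemmas \ref{BW} and \ref{corner} (2), $\one_{\cM^+}\phi_\psi$ is a solution in this box. By Lemmas \ref{horUC} and \ref{tube} (2), $\phi_\psi=0$ on $C$ too.

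The same holds for components of $\cM^-$. So $\Im\Lambda_0(f,f')=0$ for real $f,f'$ supported in the wedges, and by Lemma \ref{cont} for all real $f,f'$. Hence $(1-\Pi)K$ satisfies \eqref{ccr}. Its wave front set lies in that of $K$. Finally $\Lambda_0$ is smooth, as a difference of Hadamard two-point functions, and $\Pi KV=0$.
\end{proof}

{\em From now on we replace $K$ by $(1-\Pi)K$, so that $\Ker L=\{0\}$.}

\subsection{The KMS property}
For $C\subset M$ open, let $H(C)$ be the closure of $K\coinf(C;\rr)$, and let $H^\pm=H(\cM^\pm)$. We define measures by $(\psi|\e^{\ii tL}\psi')=\int\e^{\ii t\lambda}\mu_{\psi,\psi'}(d\lambda)$.

\begin{proposition}\label{KMS}
The wedges are connected and {\rm (C1)} holds. For $\psi,\psi'\in H^+$,
\begin{equation}\label{kms}
\mu_{\psi,\psi'}(-d\lambda)=\e^{-\beta\lambda}\,\overline{\mu_{\psi,\psi'}}(d\lambda).
\end{equation}
The operator $\e^{-\beta L/2}$ restricts to a real linear bijection $j:H^+\to H^-$ which commutes with $\e^{\ii tL}$ and satisfies $(j\psi|j\psi')=\overline{(\psi|\psi')}$.
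\end{proposition}
\begin{proof}
Fix a box $\cU$ and let $C^\pm$ be the components of $\cM^\pm$ meeting it. Let $H_0^\pm$ be the real span of the vectors $\e^{\ii tL}k^\pm F$, for $t\in\rr$ and $F\in\coinf(\cU\setminus\cB;\rr)$. By Lemma \ref{cont}, $H_0^\pm\subset H(C^\pm)$.

We first show that this inclusion is dense. Suppose that $\psi\in\ch$ and $\Im(\psi|H_0^+)=0$. Fix a broken generator with endpoints $p,q\notin\cB$. By Lemmas \ref{corner} (1) and \ref{horUC}, $V(\one_{\cM^+}\phi_\psi)$ vanishes near it. By Lemma \ref{tube} (1), $V\phi_\psi=0$ in $I(p,q)$. This also applies to each $\e^{\ii tL}\psi$, so $V\phi_\psi=0$ in $C^+$ by Lemma \ref{tube} (2). Thus on $C^+$ the solution $\phi_\psi$ equals its time average, which vanishes since $\Ker L=\{0\}$. So $\Im(\psi|H(C^+))=0$, and density follows from the Hahn-Banach theorem. The proof for $C^-$ is the same.

Let $\psi,\psi'\in H_0^+$. By Lemma \ref{BW}, $\e^{-\beta L/2}$ maps $H_0^+$ onto $H_0^-$. The wedges are causally disjoint, so $(\psi|\e^{\ii tL}\e^{-\beta L/2}\psi')$ is real for all $t$. This is \eqref{kms}, and it implies
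\[
(\e^{-\beta L/2}\psi|\e^{-\beta L/2}\psi')=\int\e^{-\beta\lambda}\mu_{\psi,\psi'}(d\lambda)=\overline{(\psi|\psi')}.
\]
Since $\e^{-\beta L/2}$ is closed, both identities extend to $H(C^+)$, and $\e^{-\beta L/2}H(C^+)=H(C^-)$.

Now \eqref{kms} shows that $C^+$ determines $\beta$, and hence $H(C^-)$. The space $H(C^-)$ determines $C^-$, because $\Im(\cdot|\cdot)$ is non-zero on it and vanishes between different components. So all points of $\cB\cap\partial C^+$ have the same $\kappa$ and lie in $\partial C^-$. The same holds with $+$ and $-$ exchanged. Therefore $\Sigma\cap\overline{C^+\cup C^-}$ is open and closed in $\Sigma$, and $C^\pm=\cM^\pm$.
\end{proof}

\subsection{Subcriticality}
\begin{proposition}\label{sub}
Condition {\rm (C3)} holds.
\end{proposition}
\begin{proof}
We use a one-particle form of Bogoliubov's inequality. Let $f,f'\in\coinf(\cM^+;\rr)$, $\psi=Kf$ and $\psi'=Kf'$. By \eqref{energy}, \eqref{ccr} and \eqref{kms},
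\begin{align*}
E(Gf,Gf)&=2(\psi|L\psi)=2\int_0^\infty\lambda(1-\e^{-\beta\lambda})\,\mu_{\psi,\psi}(d\lambda),\\
\langle f,Gf'\rangle&=-2\Im\int_0^\infty(1-\e^{-\beta\lambda})\,\mu_{\psi,\psi'}(d\lambda).
\end{align*}
Since $1-\e^{-\beta\lambda}\leq\beta\lambda$, the Cauchy-Schwarz inequality gives
\[
|\langle f,Gf'\rangle|^2\leq2\beta\,\|Kf'\|^2\,E(Gf,Gf).
\]
Given real $a,a'\in\coinf(\Sigma^+)$, choose $f$ with $Gf=a$ and $VGf=0$ on $\Sigma^+$, and $f'$ with $\varrho Gf'=(0,a')$. By Lemma \ref{cont} we get $|\int aa'd\sigma|^2\leq C\|a'\|_{L^2}^2Q[a]$, for $a'$ supported in a fixed compact subset of $\Sigma$. Taking the supremum over $a'$ gives (C3), because $N$ is locally bounded.
\end{proof}

\section{Construction of the wedge reflection}\label{secR}
In this section we show that $j$ is induced by a conformal wedge reflection. {\em For objects on the side of $\cM^-$, marked with a prime, all causal notions refer to the reversed time orientation of $M$.} Thus $V$ is future directed in both wedges.

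\subsection{Corresponding points}
Set $T=-j$. For $\psi\in H^+$, the solution $\phi_\psi$ vanishes in $\cM^-$ and $\phi_{T\psi}$ vanishes in $\cM^+$. We regard them as solutions in $\cM^+$ and $\cM^-$ respectively. By Lemma \ref{BW} and Prop. \ref{KMS} they have the same horizon data:
\begin{equation}\label{data}
\int_{\cM^+}\phi_\psi\,PF=\int_{\cM^-}\phi_{T\psi}\,P(F\circ\iota),\qquad F\in\coinf(\cU\setminus\cB).
\end{equation}
Let $H^\pm_\infty=H^\pm\cap\bigcap_k\Dom L^k$, so that $TH^+_\infty=H^-_\infty$. The subspace $K\coinf(\cM^\pm;\rr)$ is dense in $H^\pm$ and invariant under $\e^{\ii tL}$. Hence it is dense in $H_\infty^\pm$ for the graph norm of each $L^k$.

\begin{definition}
For $x\in\cM^+$ and $x'\in\cM^-$ we write $x\sim x'$ if there is $c\neq0$ such that $\phi_\psi(x)=c\,\phi_{T\psi}(x')$ for all $\psi\in H^+_\infty$.
\end{definition}

\begin{lemma}\label{rel}
The relation $\sim$ is closed in $\cM^+\times\cM^-$ and invariant under $\Phi_t$. Each point is related to at most one point.
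\end{lemma}
\begin{proof}
The evaluation functionals are non-zero and depend continuously on the point, so $\sim$ is closed. Invariance is clear. If $x\neq y$ are related to the same point, then $G\delta_x$ and $G\delta_y$ are proportional in $\cM^+$. By (G) all null geodesics through $x$ pass through $y$, say with $y\in J^+(x)$. After meeting at $y$ they enter $I^+(x)$. So $\partial J^+(x)\cap\cM^+$ lies in the compact set $J(x,y)$. But it meets every orbit in $\cM^+$, and $\Sigma^+$ is not compact. This is a contradiction. The proof in $\cM^-$ is the same.
\end{proof}

\subsection{The local step}
We treat two situations together. Each involves a set $Z$, a map $z\mapsto z'$ on $Z$, and a future directed causal curve $\ell\subset Z$ from $p_0$ to $q_0$.
\begin{itemize}
\item[(H)] $Z=\cU\cap\partial\cM^+$, $z'=\iota z$, and $\ell$ is a broken generator with corner $\theta\neq p_0,q_0$.
\item[(I)] $Z\subset\cM^+$ is open, and $z\mapsto z'$ is a diffeomorphism onto an open subset of $\cM^-$ with $z\sim z'$. The curve $\ell$ is a segment of an orbit of $V$, and each of $\ell,\ell'$ lies in a good set.
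\end{itemize}

\begin{proposition}\label{local}
In both cases, for each $x\in I(p_0,q_0)$ there is $x'\in J(p_0',q_0')\cap\cM^-$ with $x\sim x'$.
\end{proposition}
\begin{proof}
For $z\in Z$ let $\ell_z=\{z\}$ in case (I). In case (H) let $\ell_z$ be the segment of generator from $\cB$ to $z$. For $\psi\in H^+_\infty$ we have
\begin{equation}\label{transfer}
\ell_z\cap S(\phi_\psi)=\emptyset\iff\ell_z'\cap S(\phi_{T\psi})=\emptyset.
\end{equation}
In case (I) this follows from the definition of $\sim$. In case (H) it follows from \eqref{data} and Lemmas \ref{corner} (2) and \ref{horUC}.

We may assume $x\notin\ell$. Let $p$ be the last point of $\ell$ in $J^-(x)$ and $q$ the first point of $\ell$ in $J^+(x)$. They are interior points of $\ell$ with $p\ll q$ and $p'\ll q'$. In case (H) they lie on opposite sides of $\theta$. Near $p$ and $q$ the light cone of $x$ is a smooth hypersurface transverse to $\ell$.

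Define a distributional solution $\eta$ in $\cM^-$ by
\[
\langle h,\eta\rangle=\phi_{T^{-1}Kh}(x),\qquad h\in\coinf(\cM^-;\rr).
\]
By Lemma \ref{reg} and the density noted above, $\eta\neq0$. Let $f_i\to\delta_x$ be real mollifiers. Since $\langle h,\phi_{TKf_i}\rangle=\langle f_i,\phi_{T^{-1}Kh}\rangle$, we have $\phi_{TKf_i}\to\eta$. Thus $\eta$ is the image under $T$ of $G\delta_x$.

\smallskip
{\em Step 1: $\supp\eta\subset J^+(p')\cup J^-(q')$.}
Let $h$ be supported outside this set. Then $Gh$ vanishes near the arc of $\ell'$ from $p'$ to $q'$. By \eqref{transfer}, $S(\phi_{T^{-1}Kh})$ misses the arc of $\ell$ from $p$ to $q$. So it misses a slightly longer arc, from $p_1$ to $q_1$. We have $x\in I(p_1,q_1)$, and Lemma \ref{tube} gives $\langle h,\eta\rangle=0$.

\smallskip
{\em Step 2: a second region where $\eta$ vanishes.}
Let $Z_-$ and $Z_+$ be small neighborhoods of $p$ and $q$ in $Z$, with $J(x)$ removed. By transversality we can take them to be open half-balls in suitable coordinates. We take them so small that $Z'_\pm$ lie in the good set containing $\ell'$, and $\tilde p'\ll\tilde q'$ for all $\tilde p\in Z_-$, $\tilde q\in Z_+$. Set
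\[
\cF=I^+(Z_-'),\qquad\cP=I^-(Z_+').
\]
We claim that $\eta=0$ in $\cF\cap\cP$.

Fix $\tilde p\in Z_-$ and $\tilde q\in Z_+$. Choose paths $p_s,q_s$ starting at a common point of $\ell$ between $p$ and $q$, namely $\theta$ in case (H). Let them run along $\ell$ into $Z_-$ and $Z_+$, and then inside these sets to $\tilde p$ and $\tilde q$. The union of the sets $\ell_{p_s},\ell_{q_s}$ is compact and misses $J(x)$. So it misses $\supp Gf_i$ for large $i$. By \eqref{transfer} the paths $p_s',q_s'$ miss $S(\phi_{TKf_i})$. By Lemma \ref{tube}, $\phi_{TKf_i}=0$ in $I(\tilde p',\tilde q')$. Letting $i\to\infty$ proves the claim.

\smallskip
{\em Step 3: two null geodesics.}
We claim that $(J^-(q')\setminus\cP)\cap\cM^-$ lies in a single null geodesic $\gamma_+$ through $q'$. Let $z\neq q'$ be in this set. Since $I^-(q')\subset\cP$, a null geodesic joins $z$ to $q'$. Let $X$ be its future tangent at $q'$.

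Write $Z_+'=\{\vartheta<0\}$ near $q'$, with $\vartheta$ a defining function on $Z'$. Suppose $Y\in T_{q'}Z'$ has $d\vartheta(Y)<0$ and $\rg(X,Y)<0$. Then a curve in $Z'$ with velocity $Y$ enters $Z'_+\cap I^+(z)$, which contradicts $z\notin\cP$. So the restriction of $\rg(X,\cdot)$ to $T_{q'}Z'$ is a multiple of $d\vartheta$.

In case (I) this fixes the direction of $X$. In case (H), $X$ is one of the two null normals of the space-like surface $\{\vartheta=0\}\subset\cH_A$. It is not tangent to $\cH_A$, because $z\in\cM^-$. This proves the claim. In the same way $(J^+(p')\setminus\cF)\cap\cM^-$ lies in a null geodesic $\gamma_-$ through $p'$.

\smallskip
{\em Step 4: $\eta$ comes from one point.}
Consider the closed sets
\[
A_+=J^+(p')\setminus\cP,\qquad A_-=J^-(q')\setminus\cF.
\]
By Steps 1--3, $\supp\eta\setminus(A_+\cup A_-)\subset\gamma_-\cup\gamma_+$. Since $d\geq3$, a generic short time-like segment misses these two curves. So Lemma \ref{tube} gives $\supp\eta\subset A_+\cup A_-$. By Step 3,
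\[
A_0:=A_+\cap A_-\cap\cM^-\subset J(p',q')\cap\gamma_-\cap\gamma_+.
\]
This set has at most one point, since $J(p',q')$ lies in a good set and $p'\ll q'$.

We claim that $\supp\eta\subset J(A_0)$. Let $z\in A_+\cap\cM^-$ with $z\notin J^+(A_0)$. Choose $z_1\gg z$ in $\cM^-$ with $J^-(z_1)\cap A_0=\emptyset$. The compact set $A_+\cap J^-(z_1)$ lies in $\cM^-$. Indeed its points in $I^+(p_0')$ do, by causal convexity. Any other point of it lies on the generator through $p_0'$ and $p'$, so we are in case (H). It lies strictly before $\theta$, since $J^-(z_1)$ misses $\cB$. But then it belongs to $I^-(q')\subset\cP$, which is excluded.

In the globally hyperbolic set $I^-(z_1)\cap\cM^-$, the sets $A_\pm$ are disjoint. So the part of $\eta$ supported in $A_+$ is a solution there, with past compact support. It vanishes by uniqueness for the Cauchy problem, and $z\notin\supp\eta$. The argument for $A_-$ is the time reverse, and the claim follows. Since $\eta\neq0$, we conclude that $A_0=\{x'\}$ and $\supp\eta\subset J(x')$.

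\smallskip
{\em Step 5: $x\sim x'$.}
The Cauchy data of $\eta$ on the surface $\Phi_t\Sigma^-$ through $x'$ are supported at $x'$. So $\langle h,\eta\rangle$ is a finite linear combination of derivatives at $x'$ of the Cauchy data of $Gh$. Let $k$ be the integer with
\[
k-\tfrac12\leq\tfrac{d-1}2<k+\tfrac12.
\]
By Lemma \ref{reg} (1), $\psi\mapsto\phi_\psi(x)$ is continuous on $\Dom L^k$, and $T$ preserves the graph norm. By Lemma \ref{reg} (2), our linear combination is therefore continuous on $H_{\rm c}^{k+1/2}\oplus H_{\rm c}^{k-1/2}$. The only such functionals supported at $x'$ are the multiples of the evaluation of the first component. Hence $\phi_{T^{-1}Kh}(x)=c\,Gh(x')$ with $c\neq0$. By density $x\sim x'$.
\end{proof}

\subsection{The global step}
\begin{proposition}\label{global}
The relation $\sim$ is the graph of a diffeomorphism $\Psi:\cM^+\to\cM^-$ commuting with $\Phi_t$. One has
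\begin{equation}\label{inter}
\phi_\psi=c\,\Psi^*\phi_{T\psi},\qquad\Psi^*\rg=\Omega^2\rg,\qquad P\circ c\Psi^*=c\,\Omega^2\Psi^*\circ P,
\end{equation}
where $\Omega>0$ and $c$ is a non-zero constant multiple of $\Omega^{(d-2)/2}$.
\end{proposition}
\begin{proof}
For $D\subset\cM^-$ compact, the set of points related to a point of $D$ is closed. Let $W$ be the union of the interiors of these sets. It is open and invariant. It is non-empty by case (H) of Prop. \ref{local} and Baire's theorem. By Lemma \ref{rel}, $\sim$ defines a continuous injective map $\Psi:W\to\cM^-$.

The solutions $\phi_{T\psi}$ have arbitrary $1$-jets at any point of $\cM^-$. So ratios $\phi_{T\psi_i}/\phi_{T\psi_0}$ can be used as local coordinates. Their pullbacks by $\Psi$ are $\phi_{\psi_i}/\phi_{\psi_0}$. Hence $\Psi$ and $c$ are smooth. Choosing instead the $\psi_i$ so that the latter ratios are coordinates, we see that $\Psi$ is a diffeomorphism onto an open set.

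The linear form $\phi'\mapsto P(c\Psi^*\phi')(x)$ vanishes on the $2$-jets of solutions at $\Psi(x)$. These fill the hyperplane $P\phi'(\Psi(x))=0$. So $P\circ c\Psi^*$ is a function times $\Psi^*\circ P$. The second order terms give \eqref{inter} on $W$; the conformal factor is positive because $d\geq3$. The first order terms give $d\log|c|=\frac{d-2}2d\log\Omega$.

Suppose $W\neq\cM^+$. Then there is a smooth curve $\gamma:[0,1]\to\cM^+$ with $\gamma([0,1[)\subset W$ and $x=\gamma(1)\notin W$. Replacing $\gamma(s)$ by $\Phi_{as}\gamma(s)$ with $a$ large, we may assume it is future time-like. For $a'$ large, $s\mapsto\Phi_{a'(1-s)}\gamma(s)$ is past time-like. Since $\Psi$ is conformal, $\Psi\gamma(s)$ stays in the compact set $J(\Psi\gamma(0),\Phi_{a'}\Psi\gamma(0))\subset\cM^-$.

So there are $x_i\in W$ such that $x_i\to x$ and $\Psi(x_i)$ converges in $\cM^-$. For $\epsilon$ small and then $i$ large, the segment $\ell=\Phi_{[-\epsilon,\epsilon]}x_i$ satisfies (I) with $Z=W$, and $x\in I(\Phi_{-\epsilon}x_i,\Phi_\epsilon x_i)$. Prop. \ref{local} gives $x\in W$, a contradiction. Thus $W=\cM^+$. Exchanging the wedges shows that $\Psi$ is onto.
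\end{proof}

\subsection{Regularity at the horizon}
\begin{proposition}\label{bdry}
$\Psi$ is the restriction of a conformal wedge reflection, and $c=\Omega^{(d-2)/2}$.
\end{proposition}
\begin{proof}
Take a broken generator in $\cU$ with endpoints $p,q\notin\cB$, and let $p'=\iota p$, $q'=\iota q$. By Prop. \ref{local}, $\Psi(I(p,q))\subset J(p',q')$. The analogous inclusion holds for $\Psi^{-1}$.

Let $\gamma$ be a future time-like curve in $I(p,q)$ ending at $q$. Then $\Psi\gamma$ has an endpoint $z'\in I^+(p')\cap J^-(q')$, which is not in $\cM^-$. By causal convexity, $z'$ is not in the chronological past of any point of the generator through $q'$. So it lies on this generator, and $z'=\iota z$ with $z$ between $\cB$ and $q$. The inclusion for $\Psi^{-1}$ gives $q\in J^-(z)$. Therefore $\Psi\gamma$ ends at $q'$.

Let $f'\in\coinf(\cM^-;\rr)$ and $\phi'=Gf'$. By \eqref{inter}, $c\Psi^*\phi'$ is the restriction of $\phi=Gf$ for some $f\in\coinf(\cM^+;\rr)$. Both $\phi$ and $\phi'$ are smooth on $M$ and vanish near $\cB$. So \eqref{data} and \eqref{green} give
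\begin{equation}\label{eqhor}
\phi=\phi'\circ\iota\quad\hbox{on }\cU\cap\cH_A\cap\{v>0\}.
\end{equation}
These solutions $\phi'$ have arbitrary $1$-jets at $q'$. Otherwise $GA\delta_{q'}$ would vanish in $\cM^-$ for some $A$ of order at most one with $A\delta_{q'}\neq0$. This contradicts (G), because all null geodesics through $q'$ but one meet $\cM^-$.

Choose then $\phi'_0,\dots,\phi'_d$ such that $y'=(\phi_i'/\phi_0')_{1\leq i\leq d}$ are coordinates on a neighborhood $U'$ of $q'$ in $M$. Let $y=(\phi_i/\phi_0)_{1\leq i\leq d}$. By \eqref{eqhor}, $\Psi_1=(y')^{-1}\circ y$ is smooth on a neighborhood $U$ of $q$ and equals $\iota$ on $\cH_A$. We take $U\cap\cM^+$ connected. Its subset where $\Psi=\Psi_1$ is closed and equals $U\cap\Psi^{-1}(U')$, so it is also open. It contains the final part of $\gamma$. Hence $\Psi=\Psi_1$ on $U\cap\cM^+$. So $\Psi$ and $c=\phi_0/\Psi^*\phi_0'$ are smooth up to $\cH_A\setminus\cB$, where $\Psi=\iota$ and $c=1$. The same holds on $\cH_B\setminus\cB$.

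Since $\Psi$ commutes with the flow, it follows that near $\Gamma$
\[
\iota\Psi(u,v,\theta)=\big(u\,a_1(uv,\theta),\,v\,a_2(uv,\theta),\,\Theta(uv,\theta)\big).
\]
Here $a_1,a_2,\Theta$ are smooth up to $uv=0$, where $a_1=a_2=1$ and $\Theta=\theta$. So $\iota\Psi$ is smooth up to $\cB$, and its differential there is the identity. The invariant functions $c,\Omega$ are also smooth in $(uv,\theta)$, and they equal $1$ at $uv=0$. This gives $c=\Omega^{(d-2)/2}$, and $d\Omega=0$ on $\cB$.

Now $\iota\Psi$ is conformal from $\rg$ to $\iota^*\rg$, and these metrics have the same Taylor series at $\cB$. By Subsect. \ref{conf}, $a_1-1$, $a_2-1$, $\Theta-\theta$ and $\Omega-1$ vanish to infinite order at $uv=0$. Set $R=\Psi$ on $\cM^+$, $R=\Psi^{-1}$ on $\cM^-$, and $R=\iota$ on the rest of a small $\iota$-invariant neighborhood of $\cB$. Then $R$ is smooth and satisfies Def. \ref{defR}.
\end{proof}

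\subsection{Proof of Thm. \ref{thmB}}
Statement (1) follows from Thm. \ref{thmA}, Props. \ref{KMS}, \ref{sub}, \ref{bdry}, and Subsect. \ref{conf}.

For (2), each sum $\Lambda_{\rm HHI}+\Lambda_0$ is clearly an invariant Hadamard two-point function. By Prop. \ref{zero} it remains to show that $\Lambda=\Lambda_{\rm HHI}$ when $\Ker L=\{0\}$.

For $\psi,\psi'\in H^+$, identity \eqref{kms} gives
\begin{equation}\label{comm}
2\ii\Im(\psi|\e^{\ii tL}\psi')=\int\e^{\ii t\lambda}(1-\e^{-\beta\lambda})\,\mu_{\psi,\psi'}(d\lambda).
\end{equation}
The measures have no atom at $0$. So $\mu_{Kf,Kf'}$ is determined by $G$ for $f,f'\in\coinf(\cM^+;\rr)$. Also by \eqref{comm}, the form $\Im(\cdot|\cdot)$ is non-degenerate on $H^+$.

Let $f\in\coinf(\cM^+;\rr)$ and $h=\Omega^{(d+2)/2}R^*f$. By \eqref{inter} and a change of variables, $\langle f,\phi_\psi\rangle=\langle h,\phi_{T\psi}\rangle$ for $\psi\in H^+_\infty$. This means $\Im(\psi|Kf)=\Im(\psi|j^{-1}Kh)$. Hence $Kh=\e^{-\beta L/2}Kf$. Since $R$ is unique, these facts determine $\Lambda$ on the two wedges, and by Lemma \ref{cont} on $M$. They apply in particular to $\Lambda_{\rm HHI}$, for which $\Ker L=\{0\}$. \qed

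\subsection{Proof of Cor. \ref{cor}}
Let $c=\Omega^{(d-2)/2}$ on $\cM^+$ and $c=1$ elsewhere. This function is smooth and invariant. Def. \ref{defR}, applied to a constant function, gives $Pc=c^{(d+2)/(d-2)}m\circ R$ on $\cM^+$. By the conformal transformation law of the scalar curvature, this becomes
\[
\Big(1-\frac{4(d-1)}{d-2}\xi\Big)\Box_\rg c=\mu\big(c-c^{\frac{d+2}{d-2}}\big)\quad\hbox{on }M.
\]
If the coefficient on the left vanishes, then $\mu\neq0$ and $c=1$. Otherwise $c-1$ solves a linear Klein-Gordon equation with a smooth invariant potential, and it is supported in $\overline{\cM^+}$. Then $c=1$ by Lemmas \ref{horUC} and \ref{tube} (2). \qed

\appendix
\section{}\label{app}
\subsection{Proof of Lemma \ref{tube}}
First, (U2) holds for distributions. Suppose that $z\in\supp\phi$ and that locally $\supp\phi\subset\{\vartheta\geq0\}$, where $\{\vartheta=0\}$ is a time-like hypersurface through $z$. Adding a quadratic term, we may assume that $z$ is a strict local minimum of $\vartheta$ on $\supp\phi$. Mollifying $\phi$ in $t$ gives solutions $\phi_\epsilon$, which are smooth because $V$ is time-like. For small $\epsilon$, the function $\vartheta$ has a local minimum on $\supp\phi_\epsilon$ close to $z$. This contradicts (U2).

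We prove (1). Starting from a small $s>0$, we may assume $p_0\ll q_0$. Suppose $x\in I(p_1,q_1)\cap S(\phi)$. Consider first the segments $[p_s,q_s]$. Continue with the broken geodesics $[p_1,x_s]\cup[x_s,q_1]$, where $x_s$ moves in the connected set $I(p_1,q_1)$ from the midpoint of $[p_1,q_1]$ to $x$. This is a continuous family of curves whose tangents lie in a compact set of future time-like vectors. The first curve and all endpoints stay at a positive distance from $S(\phi)$, for an auxiliary complete Riemannian metric. The last curve meets $S(\phi)$.

So for each small $\delta>0$ some curve of the family is at distance exactly $\delta$ from $S(\phi)$. Let this distance be attained at $y$ on the curve and $z\in S(\phi)$. For small $\delta$ the point $y$ stays away from the endpoints, hence in a compact subset of $\cM^+$. So $z\in\cM^+$.

The distance to $z$ is minimal along the curve at $y$. Its differential therefore annihilates a convex combination of the one-sided tangents at $y$, which is uniformly time-like. So for small $\delta$ the sphere of radius $\delta$ around $y$ is time-like at $z$. Since $\phi$ vanishes inside this sphere, (U2) gives a contradiction.

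For (2), let $W$ be the largest invariant open set on which $\phi=0$, and let $x\in\overline W\cap\cM^+$. For small $\epsilon$ and $y\in W$ close to $x$, we have $x\in I(\Phi_{-\epsilon}y,\Phi_\epsilon y)$. By (1), $\phi$ vanishes on this set and on all its translates. So $x\in W$, and $W$ is a union of components. \qed

\subsection{Proof of Lemma \ref{horUC}}
A null geodesic through a point of $\ell$ either leaves $\overline{\cM^+}$ at once in one of its two directions, or runs along $\ell$ to the corner $\theta_0$ and leaves there. By propagation of singularities, $\phi$ is smooth near $\ell$.

We use the following consequence of (U1), as in \cite{IK,L}. Let $\vartheta_1,\vartheta_2$ vanish at a point $z$ near $\ell$, with independent differentials, and assume that $\Ker d\vartheta_1\cap\Ker d\vartheta_2$ is space-like at $z$. {\em If $\supp\phi\subset\{\vartheta_1\geq0,\vartheta_2\geq0\}$ near $z$, then $z\notin\supp\phi$.} To see this, rescale $\vartheta_2$ so that $d(\vartheta_1+\vartheta_2)$ is not null at $z$, and set
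\[
\vartheta=\vartheta_1+\vartheta_2-C(\vartheta_1-\vartheta_2)^2.
\]
Then $\vartheta\geq0$ on $\supp\phi$ near $z$. A null vector $X\in\Ker d\vartheta(z)$ has $d(\vartheta_1-\vartheta_2)(X)\neq0$. So (U1) applies for large $C$.

With $\vartheta_1=-u$ and $\vartheta_2=v$ we find that $\phi=0$ near $\theta_0$. Suppose now that $(0,v_0,\theta_0)\in\ell\cap\supp\phi$ with $v_0>0$. Let
\[
\vartheta_C=v+C(-u+|\theta-\theta_0|^2).
\]
As $C\to\infty$, the compact set $\overline{\cM^+}\cap\{\vartheta_C\leq v_0\}$ in $\cU$ shrinks to a segment of $\ell$. So for large $C$ the function $\vartheta_C$ has a local minimum on $\supp\phi$, at a point $z$ with $v>0$ and $|u|+|\theta-\theta_0|^2\leq v_0/C$.

If $z\in\cH_A$, we apply the statement in italics to $-u$ and $\vartheta_C-\vartheta_C(z)$. If $z\in\cM^+$, then \eqref{guu} gives $\rg^{-1}(d\vartheta_C,d\vartheta_C)\geq4C-O(C^{1/2})>0$ at $z$, and we apply (U2). Both cases are contradictory. The part of $\ell$ in $\cH_B$ is treated in the same way. \qed

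\end{document}
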